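\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\A}{\mathcal A}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\title[$s$-Schr\"odinger maps in the critical Sobolev space]{Global well-posedness of the $s$-Schr\"odinger maps in the critical Sobolev space in $n\geq2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The equation $\partial_tu=-u\wedge(-\Delta)^su$ for maps $u:\R\times\R^n\to\Sp$ is shown to be globally well-posed, with scattering, for data that are small in $\dot H^{n/2}$. This holds for all $s\in(0,1)$ and $n\ge2$ with $(n,s)\ne(2,\frac12)$, and so includes three-dimensional half-wave maps. The flow is Lipschitz in $L^2$ uniformly in time. We show that this last property fails for every other pair $(n,s)$.
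\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the Cauchy problem
\begin{equation}\label{eq}
\begin{cases}
\partial_tu=-u\wedge(-\Delta)^su,\qquad u:\R\times\R^n\to\Sp,\\
u(0)=u_0,
\end{cases}
\end{equation}
whose scaling-critical Sobolev space is $\dot H^{n/2}$ for every $s$.

For Schr\"odinger maps, $s=1$, small data in $\dot B^{n/2}_{2,1}$ were treated for $n\ge3$ in \cite{IK,B08}. Small data in $\dot H^{n/2}$ were treated for $n\ge4$ in \cite{BIK}, and for $n\ge2$ by Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT}.

For half-wave maps, $s=\frac12$, global regularity for small critical Besov data is due to Krieger and Sire \cite{KS} if $n\ge5$ and to Kiesenhofer and Krieger \cite{KK} if $n=4$. Liu \cite{Liu} considered Sobolev data in high dimensions. Marsden \cite{Ma} reached $n=3$ for Besov data with additional angular regularity.

For $\frac12<s<1$, Dughayshim and Schikorra \cite{DS} recently constructed global solutions when $n\ge5$, $u_0-Q\in B^{\sigma_0+1}_{2,1}$ with $Q\in\Sp$ and $\sigma_0\ge\frac n2+10$, and $\|u_0\|_{\dot B^{n/2}_{2,1}}\le\epsilon(n,s,\sigma_0)$. They also bounded the $\dot B^\sigma_{2,1}$ norms for $\frac n2\le\sigma\le\sigma_0$. Their work was preceded by a subcritical local theory \cite{Du} and the study of a model equation \cite{DRS}. We prove the fractional counterpart of \cite{BIKT}.

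\begin{theorem}\label{main}
Let $s\in(0,1)$, $n\ge2$, $(n,s)\ne(2,\frac12)$ and $Q=(0,0,1)$. There is $\epsilon=\epsilon(n,s)>0$ such that every $u_0$ in
\[
\mathcal B=\{u_0\in H^{n/2}_Q:\|u_0\|_{\dot H^{n/2}}\le\epsilon\}
\]
gives rise to a solution $u\in C_b(\R;H_Q^{n/2})$ of \eqref{eq} with the following properties, for all $\sigma\ge\frac n2$.
\begin{enumerate}
\item For $1\le q\le\infty$ we have $\sup_t\|u(t)\|_{\dot B^\sigma_{2,q}}\les_\sigma\|u_0\|_{\dot B^\sigma_{2,q}}$.
\item The map $u_0\mapsto u$ is continuous from $\mathcal B\cap H^\sigma_Q$ to $C_b(\R;H^\sigma_Q)$, and
\begin{equation}\label{lip}
\sup_{t\in\R}\|u(t)-\tilde u(t)\|_{L^2}\le C\|u_0-\tilde u_0\|_{L^2}.
\end{equation}
\item If $u_0\in H_Q^\sigma$ and $\sigma>\frac n2+3$, then $u$ is the only solution in $L^\infty_{\rm loc}(\R;H^\sigma_Q)$. In general, $u$ is the unique limit in $C_b(\R;H^0_Q)$ of small smooth solutions whose data tend to $u_0$.
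\item If $u_0\in H^\sigma_Q$, there are $z_\pm\in H^\sigma$ such that
\[
\|(u^1+iu^2)(t)-e^{-it(-\Delta)^s}z_\pm\|_{H^\sigma}+\|u^3(t)-1\|_{H^\sigma}\to0\qquad(t\to\pm\infty).
\]
\end{enumerate}
\end{theorem}

Here $H^\sigma_Q=\{u:\R^n\to\Sp:u-Q\in H^\sigma\}$ carries the $H^\sigma$ distance, homogeneous norms of $u$ are those of $u-Q$, and a smooth solution is one in $C(I;H_Q^\infty)$. Other base points $Q$ are obtained by rotation. No bound on $\|u_0-Q\|_{L^2}$ is assumed, and $u_0$ need not be uniformly close to $Q$. Taking $q=1$ recovers \cite[Theorem 1.1]{DS}.

The range of $(n,s)$ cannot be enlarged.

\begin{theorem}\label{sharp}
Let $n=1$ and $s\in(0,1)$, or let $(n,s)=(2,\frac12)$. There are no constants $\epsilon,C>0$ such that all data in $H^\infty_Q$ with $\dot H^{n/2}$ norm at most $\epsilon$ have global smooth solutions satisfying \eqref{lip}.
\end{theorem}

Theorem \ref{sharp} concerns stability. We do not decide global regularity in these cases; see \cite{GL} for global solutions when $(n,s)=(1,\frac12)$.

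The proof in \cite{DS} uses the Coulomb gauge together with local smoothing and maximal estimates. We instead measure each dyadic piece of the solution in a frame tangent to the lower-frequency part of the map. Freezing this frame at one point makes the nonlinearity exactly cubic, see \eqref{cubic}. The frame is obtained by parallel transport in the frequency parameter. It is a variant of Tao's microlocal gauge \cite{Tao}, in the continuous form of \cite{ST}, and plays the role of the caloric gauge in \cite{BIKT}. As in \cite{Tat,BIKT}, we use frequency envelopes and compare solutions through the linearized equation.

The nonlinear terms are then controlled by one bilinear $L^2$ estimate. For $s>\frac12$ we prove it by the interaction Morawetz method of \cite{PV}, in the spirit of \cite{Do,IT}. For $s\le\frac12$ we use the $U^2$--$V^2$ method of \cite{KoT,HHK}. The idea that only the high-frequency factor should be placed in $V^2$ comes from Candy and Herr \cite{Ca,CH}. Lemma \ref{V2} obtains such an estimate without angular separation, which is what gives $(n,s)=(3,\frac12)$. For $s=1$, a different space carrying the bilinear estimate was recently built in \cite{B26}.

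\subsection*{Outline}
Section \ref{s:res} contains the linear and bilinear theory. Section \ref{s:red} constructs the gauge, and Sections \ref{s:I} and \ref{s:II} estimate the resulting equation. Theorem \ref{main} is proved in Section \ref{s:proof}. The appendices contain two elementary lemmas, the local theory, and the proof of Theorem \ref{sharp}.

\section{Resolution spaces}\label{s:res}
\subsection*{Notation}
Outside Appendix \ref{s:sharp}, $(n,s)$ is as in Theorem \ref{main}, and implicit constants may depend on it. Put
\[
L=(-\Delta)^s,\qquad\theta=\min(1,2s),\qquad\delta=(\theta-s)/8,\qquad b=s+4\delta,
\]
so that $\theta/2\le s<b<\theta$. We write $D=-i\nabla$ and $\tau_yf=f(\cdot-y)$. The norm $\|\cdot\|_p$ is taken in all variables, and time comes first in mixed norms. Functions on a time interval are extended by zero. Set
\[
B(f,g)=fLg-gLf,\qquad
\Gamma(f,g)=C_{n,s}\int\frac{(f-\tau_hf)\cdot(g-\tau_hg)}{|h|^{n+2s}}\,dh,
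\]
normalized so that $L(f\cdot g)=f\cdot Lg+g\cdot Lf-\Gamma(f,g)$. The dot product on $\mathbb C^3$ is bilinear.

\subsection*{Frequency projections}
Fix a smooth radial $0\le\chi\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Let $f_{\le r}=P_{\le r}f=\chi(D/r)f$ for $r>0$, and $f_{>r}=f-f_{\le r}$. The letters $\lambda,\mu,\Lambda$ range over $2^{\mathbb Z}$, and $f_\lambda=P_\lambda f=f_{\le\lambda}-f_{\le\lambda/2}$. We abbreviate
\[
P=P_1,\qquad\tilde P=P_{\le2}-P_{\le1/4},\qquad P'=P_{\le4}-P_{\le1/8}.
\]
A function \emph{has frequency $\lambda$} if its spatial Fourier support lies in $\{\lambda/8\le|\xi|\le8\lambda\}$. Let $\tilde L=q_0(D)$, where $q_0\in C_c^\infty$ is real and equals $|\xi|^{2s}$ near $\{1/8\le|\xi|\le8\}$.

Our assumption on $(n,s)$ says that the Hessian of $|\xi|^{2s}$ has rank at least two. Stationary phase gives
\begin{equation}\label{disp}
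\|e^{-itL}m(D)\|_{L^1\to L^\infty}\les_m\la t\ra^{-1},\qquad m\in C_c^\infty(\R^n\setminus\{0\}).
\end{equation}
Hence \cite{KeT} functions of frequency $1$ obey the Strichartz estimate
\begin{equation}\label{str}
\|f\|_{L^\infty L^2}+\|f\|_4\les\|f(t_0)\|_2+\|(i\partial_t-L)f\|_{4/3}.
\end{equation}

\subsection{Definition of the spaces}
For $s\le\frac12$, let $\A_1$ consist of the free waves $e^{-itL}g$ of frequency $1$ with $\|g\|_2\le1$. For $s>\frac12$, let $\A_1$ consist of all $f\in{\rm Lip}(J;L^2)$ of frequency $1$, with $J$ any compact interval, such that
\[
[f]:=\|f\|_{L^\infty L^2}+\|f\|_4+\sup_y\|\tau_yf\,(i\partial_t-L)f\|_{L^1(J\times\R^n)}^{1/2}\le1.
\]
In both cases put $\A_\lambda=\{\lambda^{n/2}f(\lambda^{2s}t,\lambda x):f\in\A_1\}$ and
\[
\beta(\mu,\lambda)=\mu^{(n-\theta)/2}\lambda^{\theta/2-s}.
\]
Define
\begin{align*}
\|F\|_{S_\lambda}&=\|F\|_{L^\infty L^2}+\lambda^{-\frac n2}\|F\|_\infty+\lambda^{-\frac{n-2s}4}\|F\|_4+\sup_{\mu\le\lambda,\ g\in\A_\mu}\frac{\|Fg\|_2}{\beta(\mu,\lambda)},\\
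\|G\|_{Z_\mu}&=\|G\|_{S_\mu}+\sup_{\lambda\ge\mu,\ \|F\|_{S_\lambda}\le1}\frac{\|FG\|_2}{\beta(\mu,\lambda)},\\
\|G\|_M&=\sup_{\|F\|_{S_1}\le1}\|FG\|_2,\qquad\qquad\|G\|_N=\sup_{\|F\|_{S_1}\le1}\|FG\|_1.
\end{align*}
No Fourier support condition is imposed. These norms are translation invariant, are monotone in the absolute value, and satisfy Minkowski's integral inequality. In particular, bounded factors and convolutions with integrable kernels can be discarded. We use this constantly.

The spaces $Z_\lambda$ are rescalings of $Z_1$. Moreover $\|\cdot\|_{Z_\lambda}\approx\|\cdot\|_{Z_{2\lambda}}$, since the one extra scale in each supremum is controlled by the $L^4$ norms. Directly from the definitions,
\begin{gather}
\|FG\|_2\le\beta(\mu,\lambda)\|F\|_{Z_\lambda}\|G\|_{Z_\mu}\qquad(\mu\le\lambda),\label{bil}\\
\|G\|_M\le\mu^{\frac{n-\theta}2}\|G\|_{Z_\mu}\ \ (\mu\le1),\qquad
\|G\|_M\le\mu^{\frac n4}\|G\|_{Z_\mu}\ \ (\mu\ge1),\qquad\|G\|_M\le\|G\|_2,\label{M}\\
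\|GH\|_N\le\|G\|_M\|H\|_2,\qquad\|G_1G_2F\|_N\le\|G_1\|_M\|G_2\|_M\|F\|_{Z_1}.\label{N}
\end{gather}

\subsection{Estimates for resolution spaces}
\begin{lemma}\label{atoms}
If $\mu\le\lambda$, $f\in\A_\lambda$ and $g\in\A_\mu$, then $\|fg\|_2\les\beta(\mu,\lambda)$. Consequently $\|f\|_{Z_\lambda}\les1$.
\end{lemma}
\begin{proof}
The second claim follows from the first, Bernstein's inequality and \eqref{str}. If $\mu\approx\lambda$, the first follows from the $L^4$ bounds. Assume $\mu\ll\lambda$.

\textbf{Case 1: $s\le\frac12$.} Rescale to $\mu=1$, so that $\beta=1$. By Plancherel and Cauchy--Schwarz it suffices to show that
\[
\int_{|\zeta|\approx1}\delta_0(\tau-|\zeta|^{2s}-|\xi-\zeta|^{2s})\,d\zeta\les1\qquad(|\xi|\approx\lambda,\ \tau\in\R),
\]
where $\delta_0$ is the Dirac mass. For $s<\frac12$ this holds because the radial derivative of $|\zeta|^{2s}+|\xi-\zeta|^{2s}$ is at least $c-C\lambda^{2s-1}\gtrsim1$. For $s=\frac12$, let $r=|\zeta|$, $r'=|\xi-\zeta|$, and let $\vartheta$ be the angle between $\zeta$ and $\xi$. In the variables $(r,r')$, Lebesgue measure becomes
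\[
c_nr^{n-2}(\sin\vartheta)^{n-3}\frac{r'}{|\xi|}\,dr\,dr'\les dr\,dr',
\]
since $n\ge3$. The bound follows.

\textbf{Case 2: $s>\frac12$.} Rescale to $\lambda=1$ and restrict to the common time interval $J$. Convolution with an integrable kernel is bounded for $[\,\cdot\,]$. After a finite angular decomposition and a rotation, we may therefore assume $\xi_1\gtrsim1$ on the Fourier support of $f$. Put
\[
a(r)=\arctan(\mu r),\qquad\rho=a',\qquad
\mathcal I(t)=\iint a(x_1-y_1)|f(t,x)|^2|g(t,y)|^2\,dx\,dy.
\]
Then $|\mathcal I|\les1$ and, by the definition of $[\,\cdot\,]$,
\[
\mathcal I'=\int\la i[L,a(\cdot-y_1)]f,f\ra|g(y)|^2dy+\int\la i[L,a(x_1-\cdot)]g,g\ra|f(x)|^2dx+O_{L^1(J)}(1).
\]
In the pairings, $L$ may be replaced by $\tilde L$ and by $\mu^{2s}q_0(D/\mu)$, respectively.

We have $|\rho'|\le\mu\rho$ and $\rho(r+h)\le2\la\mu h\ra^2\rho(r)$. Thus rapidly decreasing kernels at scale $1$ or $\mu^{-1}$ act boundedly on $L^2(\rho(x_1)dx)$, uniformly in $\mu\le1$. Since $|a(r+h)-a(r)|\les|h|\la\mu h\ra^2\rho(r)$, we get
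\[
|\la i[L,a]g,g\ra|\les\mu^{2s-1}\int\rho|g|^2.
\]
On the Fourier support of $f$ write $\partial_1q_0=m^2$, with $m\in C_c^\infty$ real and positive there. Then $f$ is the convolution of $m(D)f$ with a Schwartz function. The bound
\[
|a(r+h)-a(r)-h\rho(r)|+|\rho(r+h)-\rho(r)|\les\mu\la h\ra^4\rho(r)
\]
gives, for small $\mu$,
\begin{align*}
\la i[L,a]f,f\ra&=\la\rho\,m(D)^2f,f\ra+O\Big(\mu\int\rho|f|^2\Big)\\
&=\int\rho|m(D)f|^2+O\Big(\mu\int\rho|f|^2\Big)\gtrsim\int\rho|f|^2.
\end{align*}
Both estimates hold for all translates of $a$. As $\mu^{2s-1}\ll1$, integrating $\mathcal I'$ yields
\[
\int_J\iint\rho(x_1-y_1)|f(x)|^2|g(y)|^2\,dx\,dy\,dt\les1.
\]
Finally $|g(x)|^2\les\mu^{n-1}\int\rho(x_1-y_1)|g(y)|^2dy$, because $g$ has frequency $\mu$. Hence $\|fg\|_2^2\les\mu^{n-1}=\beta(\mu,1)^2$.
\end{proof}

For $\phi\in C(J;L^2)$ let
\[
\|\phi\|_{V^2}=\|\phi\|_{L^\infty L^2}+\sup_{t_0<t_1<\cdots}\Big(\sum_k\|e^{it_{k+1}L}\phi(t_{k+1})-e^{it_kL}\phi(t_k)\|_2^2\Big)^{1/2}.
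\]
\begin{lemma}\label{V2}
If $s\le\frac12$ and $\phi\in C(J;L^2)$ has frequency $\lambda$, then $\|\phi\|_{S_\lambda}\les\|\phi\|_{V^2}$.
\end{lemma}
\begin{proof}
First consider a step wave $f=\sum_{k=1}^K1_{J_k}e^{-itL}f^{(k)}$ of frequency $\lambda$, with consecutive intervals $J_k$ and $\|f^{(k)}\|_2\le1$. We claim that
\begin{equation}\label{step}
\|f\|_{S_\lambda}\les K^{1/4}.
\end{equation}
The Lebesgue norms are bounded by \eqref{str} and Bernstein's inequality. For the supremum, fix $\mu\le\lambda$ and rescale to $\mu=1$. Let $Tg=f\,e^{-itL}m(D)g$, where $m\in C_c^\infty(\R^n\setminus\{0\})$ equals $1$ on $\{1/8\le|\xi|\le8\}$. We bound $TT^*$ on $L^2_{t,x}$.

The part $\sum_k1_{J_k}TT^*1_{J_k}$ has norm $O(1)$ by Lemma \ref{atoms}, whose proof allows annuli of any fixed width. By \eqref{disp} and H\"older's inequality, the kernel of $TT^*$ at times $(t,t')$ has norm $O(|t-t'|^{-1})$ on $L^2_x$. Hilbert's inequality therefore gives $\|1_{J'}TT^*1_{J''}\|\les1$ for any disjoint intervals $J',J''$. Bisect the list $J_1,\dots,J_K$ repeatedly, as in the Rademacher--Menshov argument. At each level, the interactions between sibling intervals form a block-diagonal operator of norm $O(1)$. Hence $\|TT^*\|\les\log(2K)$, which proves \eqref{step}.

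Now let $\|\phi\|_{V^2}\le1$. For $j\ge0$, start a new interval whenever $e^{itL}\phi$ has moved by $2^{-j}$ in $L^2$. This produces a step wave $\phi^j$ with at most $4^j+1$ steps and $\|\phi-\phi^j\|_{L^\infty L^2}\le2^{-j}$. By \eqref{step}, $\|\phi^0\|_{S_\lambda}\les1$ and $\|\phi^{j+1}-\phi^j\|_{S_\lambda}\les2^{-j/2}$. Sum in $j$.
\end{proof}

\begin{lemma}\label{prod}
If $f\in{\rm Lip}(J;L^2)$ has frequency $\lambda$, then
\begin{equation}\label{crude}
\|f\|_{Z_\lambda}\les(1+\lambda^s|J|^{1/2})\|f\|_{L^\infty L^2}+\big(|J|\,\|f\|_{L^\infty L^2}\|\partial_tf\|_{L^\infty(J;L^2)}\big)^{1/2}.
\end{equation}
For arbitrary $f,g$ and $\mu\gtrsim1$,
\begin{equation}\label{hh}
\|P(fg)\|_2+\|P(fg)\|_{Z_1}\les\mu^{(n-\theta)/2}\|f\|_{Z_\mu}\|g\|_{Z_\mu}.
\end{equation}
\end{lemma}
\begin{proof}
Elements of $\A_{\mu'}$, $\mu'\le1$, are bounded by $C\mu'^{n/2}\les\beta(\mu',1)$. So for $H$ of frequency $1$,
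\begin{equation}\label{easy}
\|H\|_{S_1}+\|H\|_{L^2L^\infty}\les\|H\|_{L^\infty L^2}+\|H\|_2.
\end{equation}
In \eqref{crude} we may take $\lambda=1$. For $s\le\frac12$ it follows from \eqref{easy}, as $\beta(1,\cdot)=1$. For $s>\frac12$ its right side controls $[f]$, and Lemma \ref{atoms} applies.

For \eqref{hh}, assume $\mu\ge1$, $\|f\|_{Z_\mu}=\mu^{-n/2}$ and $\|g\|_{Z_\mu}=1$, and let $H=P(fg)$. Then $\|H\|_2\les\mu^{-s}$ by \eqref{bil}, and $\|H\|_{L^\infty L^2}\les\|fg\|_{L^\infty L^1}\le\mu^{-n/2}$. So the left side of \eqref{easy} is $O(\mu^{-s})$. Let $\|F\|_{S_\lambda}\le1$. If $1\le\lambda\le\mu$, then
\[
\|FH\|_2\le\|H\|_{L^2L^\infty}\les\mu^{-s}\le\mu^{-\theta/2}\beta(1,\lambda).
\]
If $\lambda>\mu$, Cauchy--Schwarz gives $|H|^2\le|\varphi|^2*|f|^2$, where $\varphi$ is the kernel of $P$. Therefore
\[
\|FH\|_2\les\sup_y\|F\tau_yf\|_2\le\mu^{-n/2}\beta(\mu,\lambda)=\mu^{-\theta/2}\beta(1,\lambda).\qedhere
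\]
\end{proof}

\subsection{Linear estimates}
\begin{proposition}\label{linear}
Let $\psi\in{\rm Lip}([0,T];L^2)$ satisfy $P'\psi=\psi$ and $(i\partial_t-L)\psi=F$. Then, uniformly in $T$,
\[
\|\psi\|_{Z_1}\les d:=\|\psi(0)\|_2+\|F\|_N.
\]
\end{proposition}
\begin{proof}
If $(i\partial_t-L)\phi=P'G$ on $[0,T]$ and $\phi(T)=0$, integration by parts gives
\begin{equation}\label{dual}
\Big|\iint\psi\bar G\Big|\le d\,\|\phi\|_{S_1}.
\end{equation}

\textbf{Case 1: $s\le\frac12$.} By duality in $\ell^2L^2$ and Duhamel's formula, the square sum of the increments of $e^{itL}\psi$ over a partition $(J_k)$ equals $|\iint F\bar f|$ for some $f=\sum1_{J_k}e^{-itL}f^{(k)}$ of frequency $1$ with $\sum\|f^{(k)}\|_2^2\le1$. Lemma \ref{atoms} and the disjointness of the $J_k$ give $\|f\|_{S_1}\les1$. So $\|\psi\|_{V^2}\les d$, and $\|\psi\|_{S_1}\les d$ by Lemma \ref{V2}.

Next let $\lambda\ge1$, $\|H\|_{S_\lambda}\le1$ and $\|G_0\|_2\le1$, and take $G=HG_0$. Testing against free waves and using the definition of $S_\lambda$, we find for each interval $J$ that
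\[
\Big\|\int_Je^{itL}P'G\,dt\Big\|_2\le\|1_JG_0\|_2.
\]
Hence $\|\phi\|_{S_1}\les\|\phi\|_{V^2}\les1$. Now \eqref{dual} gives $\|H\psi\|_2\les d$, as required.

\textbf{Case 2: $s>\frac12$.} Let $G\in C_c^\infty$ with $\|G\|_{4/3}\le1$. By \eqref{str} and H\"older's inequality, $[\phi]\les1$. Lemma \ref{atoms} and \eqref{dual} give $\|\psi\|_4\les d$. Also
\[
\sup_y\|F\tau_y\psi\|_1\le d\|\psi\|_{S_1}\les d[\psi].
\]
With the $L^2$ identity this yields $[\psi]^2\les d^2+d[\psi]$. Since $[\psi]<\infty$, we conclude that $\|\psi\|_{Z_1}\les[\psi]\les d$.
\end{proof}

\section{Reduction to a modified Schr\"odinger equation}\label{s:red}
In Sections \ref{s:red}--\ref{s:II}, $u$ is a smooth solution on $I=[0,T]$, and $v\in L^\infty(I;H^s(\R^n;\R^3))$ solves the linearized equation
\begin{equation}\label{lin}
\partial_tv=-u\wedge Lv-v\wedge Lu,\qquad u\cdot v=0.
\end{equation}
Put
\begin{gather*}
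X_\lambda=\lambda^{n/2}\|u_\lambda\|_{Z_\lambda},\qquad Y_\lambda=\|v_\lambda\|_{Z_\lambda},\qquad c_r=\sup_\mu\min(\mu/r,r/\mu)^\delta X_\mu,\\
X^+_\lambda=\sum_{\mu\ge\lambda/8}\Big(\frac\lambda\mu\Big)^\delta X_\mu,\qquad
Y^+_\lambda=\sum_{\mu\ge\lambda/8}\Big(\frac\lambda\mu\Big)^\delta Y_\mu,\qquad
Y^-_\lambda=\sum_{\mu\le\lambda}\Big(\frac\mu\lambda\Big)^{\frac{n-1}2}Y_\mu.
\end{gather*}
Since $\partial_tv\in L^\infty H^{-s}$, the sequence $Y$ is bounded by \eqref{crude}. We assume that
\begin{equation}\label{boot}
\|X\|_{\ell^2}\le\eta
\end{equation}
for a small $\eta=\eta(n,s)$. Then $c_r\le\eta$ and $\sum c_\lambda^2+\int_0^\infty c_r^2\frac{dr}r\les\eta^2$. Implicit constants are independent of $T$ and $\eta$. The goal of these three sections is the following estimate.

\begin{proposition}\label{key}
Under \eqref{boot}, $\ Y_\lambda\les\|v_\lambda(0)\|_2+c_\lambda Y^+_\lambda+X_\lambda^+Y_\lambda^-$ for every $\lambda$.
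\end{proposition}

By scaling it suffices to take $\lambda=1$. Write
\[
R=c_1Y_1^++X_1^+Y_1^-,\qquad r_0=\tfrac1{16},\qquad u^\flat=u_{\le r_0},\qquad v^\flat=v_{\le r_0}.
\]

\subsection{The frame}
Averaging $\big||u_{\le r}(x)|-1\big|\le|u_{\le r}(x)-u(x')|$ over $|x'-x|\le1/r$ gives
\begin{equation}\label{near}
\big||u_{\le r}|-1\big|\les r^{-1}\|\nabla u_{\le r}\|_\infty+r^{n/2}\|u_{>r}\|_{L^\infty L^2}\les c_r.
\end{equation}
Thus $p_r=u_{\le r}/|u_{\le r}|$ is well defined. As $r\to0$, $p_r\to Q$ uniformly, and $\partial_rp_r$ and its first derivatives in $(t,x)$ are $O_u(r^{n/2-1})$ by Bernstein's inequality. So the linear equation
\begin{equation}\label{ode}
\partial_re_r=-(e_r\cdot\partial_rp_r)p_r,\qquad e_0=(1,i,0),
\end{equation}
has a solution that is $C^1$ in $(t,x)$ with bounded derivatives. The relations $e_r\cdot p_r=e_r\cdot e_r=0$ and $e_r\cdot\bar e_r=2$ are preserved. Hence $(\Re e_r,\Im e_r,p_r)$ is a positively oriented orthonormal frame. Set $e=e_{r_0}$ and $p=p_{r_0}$.

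\begin{lemma}
For space-time points $\mathbf x,\mathbf x'$ and $V\in\R^3$,
\begin{equation}\label{frame}
\begin{split}
|(e(\mathbf x)-e(\mathbf x'))\cdot V|\les{}&|V|\int_0^{r_0}\big(|\partial_ru_{\le r}(\mathbf x)|+|\partial_ru_{\le r}(\mathbf x')|\big)|u_{\le r}(\mathbf x)-u_{\le r}(\mathbf x')|\,dr\\
&+|p(\mathbf x')\cdot V|\,|u^\flat(\mathbf x)-u^\flat(\mathbf x')|.
\end{split}
\end{equation}
In particular $\|\nabla e\|_\infty\les c_1$.
\end{lemma}
\begin{proof}
Expand $V$ in the basis $e(\mathbf x'),\bar e(\mathbf x'),p(\mathbf x')$. Since $e_r\cdot p_r=0$,
\[
|e_r(\mathbf x)\cdot p_r(\mathbf x')|+|e_r(\mathbf x')\cdot p_r(\mathbf x)|\les|u_{\le r}(\mathbf x)-u_{\le r}(\mathbf x')|.
\]
This handles the component along $p(\mathbf x')$. The quantities $e_r(\mathbf x)\cdot e_r(\mathbf x')$ and $e_r(\mathbf x)\cdot\bar e_r(\mathbf x')-2$ vanish at $r=0$. By \eqref{ode} and the last display, their $r$-derivatives are controlled by the integrand in \eqref{frame}. The final claim follows from $\|r\partial_ru_{\le r}\|_\infty\les\eta$ and $\|\nabla u_{\le r}\|_\infty\les r^{1-\delta}c_1$.
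\end{proof}

\subsection{The equation}
Fix $(t,x)$, regard $p=p(t,x)$ and $e=e(t,x)$ as constant vectors, and put $w=u(t,\cdot)-p$. The constraints $|u|=1$ and $u\cdot v=0$ give
\[
p\cdot u=1-\tfrac12|w|^2,\qquad p\cdot v=-w\cdot v,\qquad e\cdot u=e\cdot w.
\]
Also $e\cdot(V\wedge V')=i[(p\cdot V)(e\cdot V')-(p\cdot V')(e\cdot V)]$. Therefore \eqref{lin} implies
\begin{equation}\label{cubic}
i\,e\cdot\partial_tv=e\cdot\big[Lv+B(w,w\cdot v)+\tfrac12B(v,|w|^2)\big].
\end{equation}
Apply $P$ and evaluate at the same point $x$. With
\[
\mathcal C(t,x)=P\big[B(w,w\cdot v)+\tfrac12B(v,|w|^2)\big](x),\qquad\nu(t,x)=-P[w\cdot v](x),
\]
we obtain $i\,e\cdot\partial_tv_1=e\cdot\tilde Lv_1+e\cdot\mathcal C$ and $p\cdot v_1=\nu$ at every point. Consequently $\psi=\tilde P(e\cdot v_1)\in{\rm Lip}(I;L^2)$ solves
\begin{equation}\label{mod}
(i\partial_t-L)\psi=\tilde P(\mathcal G+e\cdot\mathcal C),\qquad
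\mathcal G=i\partial_te\cdot v_1+e\cdot\tilde Lv_1-\tilde L(e\cdot v_1).
\end{equation}

To estimate $\nu$ and $\mathcal C$, we expand
\begin{equation}\label{exp}
w=w^\flat+\sum_{\mu\ge1/8}u_\mu,\qquad v=v^\flat+\sum_{\mu\ge1/8}v_\mu,\qquad w^\flat=u^\flat(t,\cdot)-p(t,x).
\end{equation}
We call $w^\flat,v^\flat$ \emph{low} and the other pieces \emph{high}. Low pieces have Fourier support in $\{|\xi|\le1/8\}$, so terms with only low pieces are annihilated by $P$. The value of $w^\flat$ at $x-y$ is $W_y(t,x)$, where $W_y=\tau_yu^\flat-p$.

\section{Nonlinear estimates I}\label{s:I}
This section treats $\nu$ and $\mathcal G$. By \eqref{M} and \eqref{bil}, for all $\mu\approx\mu'$ and all $y$,
\begin{equation}\label{basic}
\|u_\mu\|_M\le\mu^{-\frac\theta2}X_\mu,\qquad
\|u_{\mu'}\tau_yv_\mu\|_2\les\mu^{-s}\eta Y_\mu,\qquad
\|u_{\mu'}\tau_yu_\mu\|_2\les\mu^{-s-\frac n2}\eta X_\mu.
\end{equation}

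\begin{lemma}\label{low}
We have
\begin{gather}
\|W_y\|_M\les\la y\ra^bc_1,\qquad\|W_y\|_\infty\les\la y\ra c_1,\qquad\|Lu^\flat\|_M+\sum_{\mu\ge1/8}\|u_\mu\|_M\les c_1,\label{low1}\\
\|v^\flat\|_M+\|v^\flat\|_\infty\les Y_1^-,\label{low2}\\
\|r\partial_ru_{\le r}\|_M\les r^{-\theta/2}c_r,\qquad\|\nabla_{t,x}u_{\le r}\|_M\les r^{\theta/2}c_r\qquad(0<r\le r_0).\label{low3}
\end{gather}
\end{lemma}
\begin{proof}
Since $|u^\flat-p|=\big||u^\flat|-1\big|\le|u_{>r_0}|$, \eqref{basic} gives
\[
\|W_y\|_M\les\sum_{\mu\le r_0}(\mu|y|)^b\mu^{-\theta/2}X_\mu+\sum_{\mu>r_0}\mu^{-\theta/2}X_\mu\les\la y\ra^bc_1.
\]
The bound for $\|W_y\|_\infty$ follows from \eqref{near}. Apart from the time derivative, the remaining bounds follow by summing \eqref{basic}, \eqref{M} and $\|v_\mu\|_\infty\le\mu^{n/2}Y_\mu$.

For the time derivative, take a dyadic $\Lambda\in[8r,16r)$. The components of $u\wedge Lu$ are of the form $B(u^j,u^k)$. So $-\partial_tu_{\le r}$ is the sum of $P_{\le r}(u_{\le\Lambda}\wedge Lu_{\le\Lambda})$ and of terms $P_{\le r}B(u^j_\mu,u^k_{\mu'})$ with $\mu\approx\mu'\gtrsim r$. The first has $M$ norm at most $C\|Lu_{\le\Lambda}\|_M\les r^{\theta/2}c_r$. For the others we use
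\[
\mu^{2s}\|u_{\mu'}\tau_yu_\mu\|_M\les\mu^{\theta/2}X_\mu.
\]
For $\mu\le1$ this follows by placing $u_{\mu'}$ in $L^\infty$, and for $\mu>1$ from the $L^2$ bound in \eqref{basic}. By Lemma \ref{kernel}, these terms contribute at most
\[
C\sum_{\mu\gtrsim r}(r/\mu)^b\mu^{\theta/2}X_\mu\les r^{\theta/2}c_r.\qedhere
\]
\end{proof}

\begin{lemma}\label{normal}
$\|\nu\|_2+\|\nu\|_{Z_1}\les R$.
\end{lemma}
\begin{proof}
Insert \eqref{exp} into $\nu=-P[w\cdot v]$. If exactly one piece is high, its frequency is $\mu\approx1$. Place that piece in $Z_1$, and the low piece in $M$ for the $L^2$ bound or in $L^\infty$ for the $Z_1$ bound. By \eqref{low1} and \eqref{low2}, these terms contribute $O(R)$. If both pieces are high, their frequencies are comparable, and \eqref{hh} bounds their sum by
\[
C\sum_{\mu'\approx\mu\ge1/8}\mu^{-\theta/2}X_{\mu'}Y_\mu\les c_1\sum_{\mu\ge1/8}\mu^{\delta-\theta/2}Y_\mu\les c_1Y_1^+.\qedhere
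\]
\end{proof}

\begin{lemma}\label{gauge}
$\|\mathcal G\|_N\les\eta^2Y_1+R$.
\end{lemma}
\begin{proof}
By \eqref{frame}, \eqref{N} and \eqref{low3},
\[
\|(e-\tau_ye)\cdot\tau_yv_1\|_N\les|y|\Big(Y_1\int_0^{r_0}c_r^2\,\frac{dr}r+c_1\|\nu\|_2\Big)\les|y|(\eta^2Y_1+R).
\]
Integrating against the Schwartz kernel of $\tilde L$ bounds the commutator in $\mathcal G$. Taking difference quotients in time in \eqref{frame} gives
\[
|\partial_te\cdot v_1|\les|v_1|\int_0^{r_0}|\partial_ru_{\le r}||\partial_tu_{\le r}|\,dr+|\nu||\partial_tu^\flat|,
\]
and \eqref{N} and \eqref{low3} apply again.
\end{proof}

\section{Nonlinear estimates II}\label{s:II}
\begin{lemma}\label{cub}
$\|\mathcal C\|_N\les\eta^2Y_1+R$.
\end{lemma}
\begin{proof}
Insert \eqref{exp}. Each component of $\mathcal C$ is a combination of terms $PB(f_1,f_2f_3)$, where two of the $f_j$ are pieces of $w$ and one is a piece of $v$. Let $\Lambda\gtrsim1$ be the largest frequency. By Lemma \ref{kernel}, such a term equals
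\begin{equation}\label{rep}
\iint K(y,z)f_1(x-y)(f_2f_3)(x-z)\,dy\,dz,\qquad\iint|K|(\la y\ra+\la z\ra)^b\les\Lambda^{2s-b}=\Lambda^{s-4\delta}.
\end{equation}
The weight absorbs the growth of $\|W_y\|_M$ when at most one piece is $w^\flat$. If at least two pieces are high, the two largest frequencies are comparable to $\Lambda$, since otherwise the term vanishes.

\textbf{Case 1: at least two pieces are high, and $v$ is among the top two.} Place the product of the top two in $L^2$ and the remaining piece of $w$ in $M$. By \eqref{N}, \eqref{basic} and \eqref{low1}, the total is
\[
\les c_1\sum_{\mu\ge1/8}\mu^{s-4\delta}\mu^{-s}\eta Y_\mu\les c_1Y_1^+.
\]

\textbf{Case 2: at least two pieces are high, and $v$ is the lowest.} Place $v$ in $M$. By \eqref{M} and \eqref{low2}, the $M$ norms of its pieces up to frequency $\Lambda$ sum to $O(Y_1^-+\Lambda^{n/4+\delta}Y_1^+)$. The total is
\[
\les\sum_{\Lambda\ge1/8}\Lambda^{-4\delta-n/2}\eta X_\Lambda\big(Y_1^-+\Lambda^{n/4+\delta}Y_1^+\big)\les X_1^+Y_1^-+c_1Y_1^+.
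\]

If only one piece is high, its frequency satisfies $1/8\le\mu\le4$. This leaves two cases.

\textbf{Case 3: the pieces are $u_\mu,w^\flat,v^\flat$.} Place them in $Z_1,M,M$ in \eqref{rep}. This gives $O(X_1^+c_1Y_1^-)$.

\textbf{Case 4: the pieces are $v_\mu,w^\flat,w^\flat$.} Put $v^\natural=\sum_{1/8\le\mu\le4}v_\mu$ and $\gamma=\Gamma(u^\flat,u^\flat)$. Then $Pv^\natural=v_1$ and $\|v^\natural\|_{Z_1}\les Y_1^+$. In view of the Fourier supports, the contribution is
\[
P\Big[w^\flat\tilde L(w^\flat\cdot v^\natural)-\tfrac12|w^\flat|^2\tilde Lv^\natural-(w^\flat\cdot v^\natural)Lu^\flat+(w^\flat\cdot Lu^\flat)v^\natural\Big]-\tfrac12P(\gamma v^\natural).
\]
The first four terms are integrals, against Schwartz kernels, of a translate of $v^\natural$ times two factors of the form $W_y$ or $\tau_yLu^\flat$. By \eqref{N} and \eqref{low1}, their $N$ norm is $O(c_1^2Y_1^+)$.

For the last term let $j\in\{0,1\}$. As $\theta/2\le s<1$, \eqref{basic} and Schur's test give
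\[
\int\frac{\|\nabla^j(u^\flat-\tau_hu^\flat)\|_M^2}{|h|^{n+2s}}\,dh
\les\int\Big(\sum_{\mu\le1}\frac{\min(1,\mu|h|)}{(\mu|h|)^s}\mu^jX_\mu\Big)^2\frac{dh}{|h|^n}
\les\sum_{\mu\le1}\mu^{2j}X_\mu^2.
\]
The right side is at most $\eta^2$ for $j=0$, and is $O(c_1^2)$ for $j=1$. By \eqref{N} and Cauchy--Schwarz in $h$,
\[
\|\gamma F\|_N\les\eta^2\|F\|_{Z_1},\qquad\|(\nabla\gamma)F\|_N\les\eta c_1\|F\|_{Z_1}.
\]
With $\varphi$ the kernel of $P$, we have $P(\gamma v^\natural)=\gamma v_1+\int\varphi(y)(\tau_y\gamma-\gamma)\tau_yv^\natural\,dy$. Hence $\|P(\gamma v^\natural)\|_N\les\eta^2Y_1+c_1Y_1^+$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Proposition \ref{linear}, \eqref{mod}, and Lemmas \ref{gauge} and \ref{cub} give
\[
\|\psi\|_{Z_1}\les\|v_1(0)\|_2+\eta^2Y_1+R.
\]
The commutator $e\cdot v_1-\psi=e\cdot\tilde Pv_1-\tilde P(e\cdot v_1)$ has $Z_1$ norm at most $C\|\nabla e\|_\infty Y_1\les R$. Since $|v_1|\le|e\cdot v_1|+|\nu|$, Lemma \ref{normal} yields $Y_1\les\|v_1(0)\|_2+\eta^2Y_1+R$. Absorb the middle term.
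\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:proof}
Negative times are covered by the symmetry $u(t)\mapsto(u^1,-u^2,u^3)(-t)$.

\begin{proposition}\label{apriori}
There is $\epsilon_1(n,s)>0$ such that every $u_0\in H_Q^\infty$ with $\|u_0\|_{\dot H^{n/2}}\le\epsilon_1$ has a global smooth solution. On each $[0,T]$, for every $\sigma\ge n/2$,
\begin{equation}\label{env}
\lambda^\sigma\|u_\lambda\|_{Z_\lambda}\les_\sigma\sum_\mu\min(\mu/\lambda,\lambda/\mu)^{\delta/2}\mu^\sigma\|P_\mu u_0\|_2,
\end{equation}
and every solution $v\in L^\infty H^s$ of \eqref{lin} satisfies
\begin{equation}\label{linbd}
\sum_\lambda\|v_\lambda\|_{Z_\lambda}^2\les\|v(0)\|_2^2.
\end{equation}
\end{proposition}
\begin{proof}
Let $u$ be the solution from Proposition \ref{local}, on a compact part $[0,T]$ of its lifespan.

\emph{The critical norm.} Suppose that \eqref{boot} holds, and apply Proposition \ref{key} to $v=\partial_ju$, $1\le j\le n$. We have
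\[
\|\nabla u_\lambda\|_{Z_\lambda}\approx\lambda^{1-n/2}X_\lambda,\qquad\lambda^{n/2-1}Y_\lambda^+\les X_\lambda^+,\qquad\lambda^{n/2-1}Y_\lambda^-\les c_\lambda.
\]
With $a_\lambda=\lambda^{n/2}\|P_\lambda u_0\|_2$, it follows that
\begin{equation}\label{rec}
X_\lambda\les a_\lambda+c_\lambda X_\lambda^+.
\end{equation}
For small $\eta$, Young's inequality gives $\|X\|_{\ell^2}\les\epsilon_1$.

To justify \eqref{boot}, let $\mathcal X(J)$ denote $\|X\|_{\ell^2}$ computed on $J$. By \eqref{crude} and the smoothness of $u$, there is $h>0$ such that
\[
\mathcal X([t_0,t_1])\le C\|u(t_0)\|_{\dot H^{n/2}}+\eta/2\qquad\text{if }[t_0,t_1]\subset[0,T],\ t_1-t_0\le h.
\]
For $\epsilon_1\ll\eta$, this gives \eqref{boot} on $[0,h]$. If \eqref{boot} holds on $[0,t_0]$, then $\|u(t_0)\|_{\dot H^{n/2}}\les\mathcal X([0,t_0])\les\epsilon_1$, so $\mathcal X([0,t_1])\le C\epsilon_1+\eta/2\le\eta$. By induction \eqref{boot} holds on $[0,T]$.

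\emph{Higher norms.} To keep $\epsilon_1$ independent of $\sigma$, we use a weight that is flat at the few scales where $c_\lambda$ is not very small. Fix $\lambda_0$ and $m=\sigma-\frac n2+1$. Call $\mu$ \emph{bad} if $\max(c_\mu,c_{2\mu},c_{4\mu})>8^{-m}\eta$. There are $O(64^m)$ bad scales. Let $\omega_\mu=(\lambda_0/\mu)^{\delta/2}$ for $\mu\ge\lambda_0$. For $\mu\le\lambda_0$, put $\omega_{\mu/2}=\omega_\mu$ if $\mu$ is bad, and $\omega_{\mu/2}=2^{-m}\omega_\mu$ otherwise. Then $\omega_\mu\les_m(\mu/\lambda_0)^m$ for $\mu\le\lambda_0$. Moreover, with a constant independent of $m$,
\[
c_\lambda\omega_\lambda\les\eta\,(\mu/\lambda)^{\delta/2}\omega_\mu\qquad(\mu\ge\lambda/8).
\]
For $\mu\ge\lambda$ this holds because $\mu^{\delta/2}\omega_\mu$ is nondecreasing. For $\lambda/8\le\mu<\lambda$ we always have $\omega_\lambda\le8^m\omega_\mu$, and we have $\omega_\lambda\le\omega_\mu$ if $c_\lambda>8^{-m}\eta$. Now \eqref{rec} gives
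\[
\sup_\lambda\omega_\lambda X_\lambda\le C\sup_\lambda\omega_\lambda a_\lambda+C\eta\sup_\lambda\omega_\lambda X_\lambda.
\]
The left side is finite, so $X_{\lambda_0}\les\sup_\lambda\omega_\lambda a_\lambda$. This implies \eqref{env}. Together with the conservation of $\|u-Q\|_2$, it bounds every Sobolev norm. So $u$ is global by Proposition \ref{local}.

\emph{The linearized equation.} Proposition \ref{key} gives
\[
Y_\lambda\le C\|v_\lambda(0)\|_2+C\eta\sum_\mu\min(\mu/\lambda,\lambda/\mu)^\delta Y_\mu.
\]
The operator on the right is a contraction on both $\ell^\infty$ and $\ell^2$. Since $Y\in\ell^\infty$, iteration proves \eqref{linbd}.
\end{proof}

Fix $\Pi\in C_c^\infty(\R^3;\R^3)$ with $\Pi(V)=V/|V|$ for $\frac12\le|V|\le2$. The proof of \eqref{near} shows that $\big||P_{\le r}u_0|-1\big|\les\|u_0\|_{\dot H^{n/2}}$ for $u_0\in H_Q^{n/2}$.

\begin{proposition}\label{stab}
There is $\epsilon_2(n,s)>0$ such that \eqref{lip} holds for all $u_0,\tilde u_0\in H^\infty_Q$ with $\dot H^{n/2}$ norm at most $\epsilon_2$.
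\end{proposition}
\begin{proof}
Let $d=\|u_0-\tilde u_0\|_2>0$, and define $r$ by $r^{n/2}d=\epsilon_2$. Then $\|P_{\le r}(u_0-\tilde u_0)\|_\infty\les\epsilon_2$. Join $u_0$ to $\tilde u_0$ by the three paths
\[
\Pi(\chi(hD)u_0),\quad\Pi(\chi(hD)\tilde u_0)\quad(0\le h\le1/r),\qquad
\Pi\big(P_{\le r}((1-h)u_0+h\tilde u_0)\big)\quad(0\le h\le1).
\]
These are $C^1$ paths in $H^\infty_Q$. By Lemma \ref{moser}, their $\dot H^{n/2}$ norms are at most $C\epsilon_2\le\epsilon_1$. Since $\|\partial_h\chi(hD)u_0\|_2\les\epsilon_2h^{n/2-1}$, their total length in $L^2$ is $O(d)$.

Let $u^{(h)}$ be the solutions along one of the paths, and fix $T$. By \eqref{env} and \eqref{diff}, $h\mapsto u^{(h)}-Q$ is Lipschitz into $C([0,T];H^s)$. By interpolation it is continuous into every $C([0,T];H^m)$. The quotients $v^\kappa=(u^{(h+\kappa)}-u^{(h)})/\kappa$ are bounded in $L^\infty H^s$ and satisfy
\[
\partial_tv^\kappa=-u^{(h+\kappa)}\wedge Lv^\kappa-v^\kappa\wedge Lu^{(h)},\qquad v^\kappa\cdot(u^{(h+\kappa)}+u^{(h)})=0.
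\]
Along a sequence $\kappa\to0$ they converge, weakly in $H^s$ at each time, to a solution of \eqref{lin} around $u^{(h)}$. So \eqref{linbd} gives $\|\partial_hu^{(h)}(T)\|_2\les\|\partial_hu^{(h)}(0)\|_2$ for almost every $h$. Integrate in $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\epsilon\ll\epsilon_2$ and $u_0\in\mathcal B$. The maps $\Pi(P_{\le k}u_0)\in H_Q^\infty$ tend to $u_0$ in $H^0_Q$, and their $\dot H^{n/2}$ norms are at most $\epsilon_2$ by Lemma \ref{moser}. By Proposition \ref{stab}, their solutions converge in $C_b(\R;H^0_Q)$ to a map $u$. Any other smooth approximations of norm at most $\epsilon_2$ give the same limit, and \eqref{lip} passes to the limit. Lemma \ref{moser} and \eqref{env} give
\begin{equation}\label{env2}
\lambda^\sigma\|u_\lambda\|_{L^\infty(\R;L^2)}\les_\sigma\sum_\mu\min(\mu/\lambda,\lambda/\mu)^{\delta/2}\mu^\sigma\|P_\mu u_0\|_2
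\end{equation}
for the approximations, hence for $u$. Since $s<n/2$, the convergence also holds in $C_b(\R;H^s_Q)$. This suffices to pass to the limit in \eqref{eq} in the sense of distributions.

Young's inequality and \eqref{env2} prove (1). They also show that $\|u_{>\lambda}\|_{L^\infty H^\sigma}\to0$ as $\lambda\to\infty$, uniformly for $u_0$ in a compact subset of $\mathcal B\cap H_Q^\sigma$. Together with \eqref{lip}, this proves (2). Statement (3) follows from the construction and \eqref{diff}.

By the same tail bound and \eqref{lip}, it suffices to prove (4) in $L^2$ for the smooth solutions of Proposition \ref{apriori}. Let $z=u^1+iu^2$. By rotation invariance $Q\wedge u$ solves \eqref{lin}, so \eqref{linbd} gives $\|z_\lambda\|_4\les_u\lambda^{(n-2s)/4}$. Using \eqref{env} for $\lambda\ge1$, we get $z\in L^4(\R;W^{2,4})$. As $z$ is uniformly Lipschitz in $(t,x)$, it follows that $\|z(t)\|_\infty\to0$. For large $|t|$, therefore, $u^3=\sqrt{1-|z|^2}$. Hence $\|u^3(t)-1\|_2\to0$ and $\|u^3(t)-1\|_{H^2}\les\|z(t)\|_{W^{2,4}}^2$. The right side of
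\begin{equation}\label{zeq}
(i\partial_t-L)z=(u^3-1)Lz-zLu^3
\end{equation}
thus lies in $L^{4/3}_{t,x}$ for large $|t|$. By \eqref{str}, each $e^{itL}z_\lambda(t)$ converges in $L^2$ as $t\to\pm\infty$. Finally $\sum\|z_\lambda\|_{L^\infty L^2}^2<\infty$ by \eqref{linbd}, so $e^{itL}z(t)$ converges.
\end{proof}

\appendix
\section{Elementary estimates}
\begin{lemma}\label{kernel}
For bounded $f,g$ with Fourier support in $\{|\xi|\les\Lambda\}$,
\[
P_{\le r}B(f,g)(x)=\iint K(y,z)f(x-y)g(x-z)\,dy\,dz,\qquad
\iint|K|(\la ry\ra+\la rz\ra)^b\les r^b\Lambda^{2s-b},
\]
with $K$ independent of $f,g$. The same holds for $P$, with $r=1$.
\end{lemma}
\begin{proof}
Rescale to $r=1$, and let $\varphi$ be the kernel of the projection. We may replace $L$ by $LP_{\le C\Lambda}$, whose kernel $k$ is even and satisfies $|k(h)|\les\Lambda^{n+2s}\la\Lambda h\ra^{-n-2s}$. Then $K(y,z)=(\varphi(y)-\varphi(z))k(y-z)$. Since $b<\min(1,2s)$,
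\[
\int|\varphi(y)-\varphi(y-h)|(\la y\ra+\la y-h\ra)^b\,dy\les|h|^b,\qquad\int|h|^b|k(h)|\,dh\les\Lambda^{2s-b}.\qedhere
\]
\end{proof}

\begin{lemma}\label{moser}
If $f-Q\in L^2$, $\|f\|_\infty\les1$ and $\sigma\ge1$, then
\[
\lambda^\sigma\|P_\lambda\Pi(f)\|_2\les_\sigma\sum_\mu\min(\mu/\lambda,\lambda/\mu)\,\mu^\sigma\|f_\mu\|_2.
\]
\end{lemma}
\begin{proof}
We have $\|\Pi(f)-\Pi(f_{\le\lambda})\|_2\les\|f_{>\lambda}\|_2$. For an integer $m\ge\sigma+1$, the chain rule and the Gagliardo--Nirenberg inequality give
\[
\|P_\lambda\Pi(f_{\le\lambda})\|_2\les_m\lambda^{-m}\|\nabla^m\Pi(f_{\le\lambda})\|_2\les_m\lambda^{-m}\|\nabla^mf_{\le\lambda}\|_2.\qedhere
\]
\end{proof}

\section{Short time existence}
For $s>\frac12$, local existence is proved in \cite[Appendix C]{DS}. The argument below covers all $s\in(0,1)$. Like theirs, it uses the vanishing of the determinant of three tangent vectors.

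\begin{proposition}\label{local}
Each $u_0\in H_Q^\infty$ has a smooth solution on an interval whose length depends only on $\|u_0-Q\|_{H^{n+11}}$, and $\|u-Q\|_2$ is conserved. If $u,\tilde u\in L^\infty([0,T];H_Q^\sigma)$ are solutions and $\sigma>\frac n2+3$, then
\begin{equation}\label{diff}
\|u-\tilde u\|_{L^\infty H^s}\le C\|u_0-\tilde u_0\|_{H^s},
\end{equation}
where $C$ depends on $T$ and on their norms in $L^\infty H^\sigma$.
\end{proposition}
\begin{proof}
Define $L_\kappa$ and $\Gamma_\kappa$ by restricting the singular integrals for $L$ and $\Gamma$ to $|h|>\kappa$, where $0<\kappa\le1$. The symbol of $L_\kappa$ lies in $[0,|\xi|^{2s}]$ and is $\gtrsim1$ for $|\xi|\ge1$. The equation $\partial_tu=-u\wedge L_\kappa u$ is an ordinary differential equation in $Q+H^m$, $m>n/2$. It preserves $|u|=1$, and is then global by the tame product estimate. Like \eqref{eq}, it conserves $\|u-Q\|_2$, since $Q\wedge L_\kappa$ is skew-adjoint.

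Let $\|f\|_*^2=\|f\|_2^2+\la L_\kappa f,f\ra=\|f\|_2^2+\frac12\int\Gamma_\kappa(f,f)$. Uniformly in $\kappa$,
\begin{equation}\label{star}
\begin{gathered}
\|gf\|_*+\|\Gamma_\kappa(f,g)\|_2\les\|g\|_{W^{1,\infty}}\|f\|_*,\qquad|\la L_\kappa f,g\ra|\le\|f\|_*\|g\|_*,\\
\|L_\kappa f\|_2\les\|\la D\ra f\|_*,\qquad\|L_\kappa f\|_*\les\|\la D\ra^2f\|_*,\qquad\|L_\kappa g\|_\infty\les\|g\|_{W^{2,\infty}}.
\end{gathered}
\end{equation}
For $m\ge n+10$ put
\[
E_m=\|u-Q\|_2^2+\sum_j\la L_\kappa\partial_j^mu,\partial_j^mu\ra\approx\|\la D\ra^m(u-Q)\|_*^2,
\]
and $A=1+\|u\|_{W^{\lfloor m/2\rfloor+3,\infty}}\les1+E_{m-1}^{1/2}$. With $\partial=\partial_j$,
\[
\tfrac12\tfrac d{dt}\la L_\kappa\partial^mu,\partial^mu\ra=-\sum_{k=1}^m\binom mk\la L_\kappa\partial^mu,\partial^ku\wedge L_\kappa\partial^{m-k}u\ra.
\]
By \eqref{star}, the terms with $k\ge2$ are $O(AE_m)$.

For $k=1$ put $g=L_\kappa\partial^{m-1}u$, so that $\|g\|_2\les E_m^{1/2}$. Applying $\partial^m$ to $2u\cdot L_\kappa u=\Gamma_\kappa(u,u)$ and using \eqref{star} gives $\|u\cdot\partial g\|_2\les AE_m^{1/2}$. Hence also $\|\partial(u\cdot g)\|_2\les AE_m^{1/2}$. As $\partial u\perp u$,
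\[
\det(\partial g,\partial u,g)=(u\cdot\partial g)\det(u,\partial u,g)+(u\cdot g)\det(\partial g,\partial u,u).
\]
After an integration by parts in the last term, the integral is $O(A^2E_m)$.

Thus $|E_m'|\les_m(1+E_{m-1})E_m$. This bounds $E_{n+10}$ on an interval of the asserted length, and inductively bounds every $E_m$ on the same interval. The Arzel\`a--Ascoli theorem gives a smooth solution as $\kappa\to0$.

For $v=u-\tilde u$ we have $\partial_tv=-u\wedge Lv-v\wedge L\tilde u$. By \eqref{star}, which also holds for $\kappa=0$,
\[
\tfrac12\tfrac d{dt}\|v\|_*^2=-\la v,u\wedge Lv\ra-\la Lv,v\wedge L\tilde u\ra\les(\|u\|_{W^{1,\infty}}+\|\tilde u\|_{W^{3,\infty}})\|v\|_*^2.
\]
Gronwall's inequality gives \eqref{diff}.
\end{proof}

\section{The excluded dimensions}\label{s:sharp}
We use a vanishing dispersion limit, an idea taken from \cite{CCT}. The stability estimate that we wish to contradict supplies the compactness.

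\begin{proof}[Proof of Theorem \ref{sharp}]
Suppose that $\epsilon$ and $C$ exist, and let $a\to0^+$. Put $\ell=a^{3/2}$ if $n=1$, and $\ell={\rm diag}(a^{1/4},a^{3/2})$ if $n=2$. Fix a real $0\ne\phi_0\in C_c^\infty$, and take the data
\[
z(0)=ae^{ix_1}\phi_0(\ell x),\qquad u^3(0)=\sqrt{1-|z(0)|^2}.
\]
Then $\|u_0\|_{\dot H^{n/2}}\les\|u_0-Q\|_{H^1}\les a(\det\ell)^{-1/2}\to0$. With $\mathbf e_1$ the first coordinate vector, write the solution as
\[
z=ae^{i(x_1-t)}\phi^a(\tau,y),\qquad u^3=1-a^2\rho^a(\tau,y),\qquad\tau=a^2t,\quad y=\ell(x-2st\mathbf e_1).
\]
Use \eqref{lip} to compare $u$ with the constant $Q$, and with the solutions $(e^{-ih_1}z,u^3)(t,x+h)$ as $h\to0$. This shows that $(\phi^a,a\rho^a)$ is bounded in $L^\infty(\R;H^1_y)$, uniformly in $a$. The constraint $|u|=1$ reads $2\rho^a=|\phi^a|^2+(a\rho^a)^2$. As $n\le2$, it follows that $\rho^a$ is bounded in $H^s\cap L^4$, and then that $\rho^a=\frac12|\phi^a|^2+O_{L^2}(a^2)$.

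Equation \eqref{zeq} becomes
\[
i\partial_\tau\phi^a=a^{-2}\big(|\mathbf e_1+\ell D|^{2s}-1-2s(\ell D)_1\big)\phi^a-\rho^a|\mathbf e_1+\ell D|^{2s}\phi^a+\phi^a|\ell D|^{2s}\rho^a.
\]
Test this against $g$ with $\hat g\in C_c^\infty$. In both cases the symbol in the first term is $O(a)$ on compact sets. The operators $|\mathbf e_1+\ell D|^{2s}-1$ and $|\ell D|^{2s}$ tend to zero in norm from $H^1$ to $H^{-s}$, and from $H^s$ to $H^{-1}$. Hence, uniformly in $\tau$,
\[
i\partial_\tau\la\phi^a,g\ra=-\tfrac12\la|\phi^a|^2\phi^a,g\ra+o(1).
\]
A subsequence therefore converges for each $\tau$, weakly in $H^1$ and strongly in $L^3_{\rm loc}$, to some $\phi\in L^\infty(\R;H^1)$ with $i\partial_\tau\phi=-\frac12|\phi|^2\phi$ and $\phi(0)=\phi_0$. Thus $\phi=\phi_0e^{i\tau\phi_0^2/2}$. But then $\|\nabla\phi(\tau)\|_2\ge|\tau|\,\|\phi_0^2\nabla\phi_0\|_2$ is unbounded, a contradiction.
\end{proof}

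\end{document}
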